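\documentclass[reqno, 10pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newcommand{\CH}{{\rm CH}}
\newcommand{\Griff}{{\rm Griff}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}

\begin{document}

\title{On the Griffiths groups of hyper-K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that homological and algebraic equivalence can differ on hyper-K\"ahler varieties of $K3^{[n]}$-type, although these varieties have no odd cohomology. For every $n \geq 9$, those with a Griffiths group of infinite rank are dense in every component of the moduli space. We also obtain Griffiths groups of infinite rank on powers and on triple products of $K3$ surfaces.
\end{abstract}
\maketitle

\section*{\bf Introduction}

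\noindent Let $X$ be a smooth projective complex variety. Its Griffiths group $\Griff^p(X)$ is the $\Q$-vector space of homologically trivial cycles of codimension $p$ modulo algebraic equivalence. We are interested in products of $K3$ surfaces, and in hyper-K\"ahler varieties of $K3^{[n]}$-type, {\it i.e.}~deformations of the Hilbert scheme $S^{[n]}$ of a $K3$ surface $S$. All their intermediate Jacobians are zero.

The examples of Griffiths \cite{Gri69}, and the infinite generation theorems of Clemens, Nori and Voisin for threefolds with trivial canonical bundle \cite{Cle83, Nor89, Voi00}, rest on the Abel-Jacobi map. Classes that escape this map were found by Nori \cite{Nor93} and by Albano and Collino \cite{AC94} on complete intersections of high degree, and by Fakhruddin \cite{Fak96} on Abelian varieties. For the varieties above, it is natural to ask whether the Griffiths groups vanish. The Bloch-Beilinson conjectures predict that they do when $X$ is defined over $\Qbar$, and to our knowledge no non-zero class was known over $\CC$. We prove the following.

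\medskip
\noindent {\it Theorem.} --- Let $n \geq 9$. Every component of the moduli space of polarized varieties of $K3^{[n]}$-type contains a dense set of varieties $X$ such that $\Griff^p(X)$ is infinite-dimensional for all $10 \leq p \leq 2n - 8$.
\medskip

An explicit example is $X = S^{[n]}$, where $S$ is the elliptic $K3$ surface $y^2 = x^3 + q(s)^2$ and $q$ is a very general quartic polynomial. For this surface $\Griff^6(S^5)$ is infinite-dimensional as well. So is $\Griff^4(S \times S \times S_0)$, for every $K3$ surface $S_0$ of Picard number $20$ and every $K3$ surface $S$ that cannot be defined over a field of transcendence degree at most $3$ (Corollary~\ref{triple}). The argument has two parts.

\medskip
\noindent {\it Step 1: normal functions on $S \times E$.} --- Fix an elliptic curve $E$. The Abel-Jacobi invariant of a family of $1$-cycles on $S \times E$ gives a function $f$ of the period of $S$, whose Hessian computes the infinitesimal invariant. Curves of genus $1$ on $S$ provide one such $f$ that is not linear. Its Hecke translates then provide a large supply of Hessians.

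\medskip
\noindent {\it Step 2: a product argument.} --- The exterior product of two such cycles lives on $S^2 \times E^2$. We show that the mixed discriminant of the two Hessians, taken on an isotropic plane, depends only on its class modulo algebraic equivalence. It remains to remove $E$. If an imaginary quadratic field acts on the transcendental cohomology $T$ of $S$, the determinant of $T$ over this field is a constant Hodge structure, which can play the role of $E^2$. This moves the cycles to a power of $S$, and from there to $S^{[n]}$.

\medskip
\noindent {\it Note on the method.} --- The obstruction to algebraic equivalence that we evaluate is Voisin's \cite{Voi14}. The use of Hecke translates to obtain infinite rank is due to Nori \cite{Nor89}; see also \cite{Fak96}, the study of normal functions over Shimura varieties by Keast and Kerr \cite{KK15}, and Clozel \cite{Clo92} for cup products of translates. That $S \times E$ carries many cycles is expected from the results on threefolds quoted above ({\it cf.}~also \cite{Kah21}); what we need is control of their jets. Products of Abel-Jacobi classes were detected modulo rational equivalence, through the multiplicativity of the Leray filtration, in \cite{RS03} and \cite{Yin13}. Our explicit surfaces are half twists in the sense of van Geemen \cite{vG01}, and their determinant is handled by a quotient construction of Schoen \cite{Sch88}.

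\medskip
\noindent {\it Notation and conventions.} --- Varieties are complex, $K3$ surfaces are projective, and Chow groups have $\Q$-coefficients. Families are smooth and projective over a smooth connected base. Density refers to the Euclidean topology. For a $K3$ surface $S$, we write $\mu(S)$ for the least transcendence degree over $\Q$ of a field of definition. It is the dimension of the $\Qbar$-Zariski closure of the point defined by $S$ in a moduli space of polarized $K3$ surfaces.

\medskip
\section{\bf Normal functions on \texorpdfstring{$S \times E$}{S x E}}
\medskip

\subsection{\texorpdfstring{\!\!}{}} \label{inv} We first recall the infinitesimal invariants of cycles ({\it cf.}~\cite{Voi14}, Section 1, and \cite{EP94}). Let $\pi \colon \mathscr{X} \to B$ be a family, with Hodge bundles $\mathscr{H}^{i, j}$. A tangent vector $t$ to $B$ acts by maps $\mathscr{H}^{i, j} \to \mathscr{H}^{i - 1, j + 1}$. This action is a derivation for the cup product, is skew for the Poincar\'e pairing, and commutes with morphisms of variations of Hodge structure. It defines a differential $\overline{\nabla}$ on $\Omega_B^{\bullet} \otimes \mathscr{H}^{\bullet, \bullet}$.

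Filter $\Omega^p_{\mathscr{X}}$ by $L^l := \pi^*\Omega_B^l \wedge \Omega_{\mathscr{X}}^{p - l}$. The associated spectral sequence degenerates at $E_2$, so ${\rm Gr}_L^l R^p\pi_*\Omega^p_{\mathscr{X}}$ is the cohomology of $\overline{\nabla}$ at $\Omega_B^l \otimes \mathscr{H}^{p - l, p}$. We say that $Z \in \CH^p(\mathscr{X})$ has {\it level $l$} if its class lies in $L^lR^p\pi_*\Omega^p_{\mathscr{X}}$, and we write $\delta Z$ for its image in ${\rm Gr}_L^l$. A fiberwise homologically trivial cycle has level $1$. In that case $\delta Z$ is Griffiths' infinitesimal invariant of the normal function of $Z$ (\cite{Voi03}, Section 7.2), up to a universal constant that we suppress.

The filtration $L$ is multiplicative, and is respected by pull-back and push-forward over $B$. Hence levels add under exterior products over $B$, they are preserved by a relative correspondence $c$, and
\begin{equation} \label{mult}
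\delta(Z \times Z') = \pm\, \delta Z \wedge \delta Z', \qquad \delta(c_*Z) = c_*\delta Z.
\end{equation}

Call a section of $\Omega^2_B \otimes \mathscr{H}^{p - 2, p}$ {\it decomposable} if it is locally a sum of terms $\alpha \wedge \gamma$, with $\alpha \in \Omega^1_B$, $\gamma \in \Omega^1_B \otimes \mathscr{H}^{p - 2, p}$ and $\overline{\nabla}\gamma = 0$. Coboundaries are decomposable, so the notion makes sense for $\delta Z$ when $Z$ has level $2$.

\subsection{\it Theorem {\rm (Voisin, \texorpdfstring{\cite{Voi14}}{[Voi14]}, Theorem 0.1 and Section 1.2)}} \label{voisin} --- {\it Let $Z \in \CH^p(\mathscr{X})$ have level $2$. If $\delta Z$ is not decomposable on any dense Zariski-open subset of $B$, then $Z_b$ is not algebraically trivial for very general $b \in B$. \qed}

\subsection{\texorpdfstring{\!\!}{}} \label{potential} Fix an elliptic curve $E$ with a non-zero holomorphic form $\omega$, and an integer $d > 0$. In this section all $K3$ surfaces carry a primitive polarization of degree $2d$. Let $V$ be their primitive rational cohomology, a quadratic space of signature $(2, 19)$, and let $\mathscr{D} \subset \mathbb{P}(V_{\CC})$ be the period domain. The group ${\rm O}(V_{\R})$ acts transitively on $\mathscr{D}$. Since it is generated by reflections, ${\rm O}(V)$ is dense in it.

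Let $\mathscr{S} \to B$ be a family of such surfaces, and let $Z \in \CH^2(\mathscr{S} \times E)$ be fiberwise homologically trivial. Locally on $B$, choose a marking, a continuous family of $3$-chains $\Gamma_b$ with boundary $Z_b$, and a holomorphic lift to $H^3(S_b \times E, \CC) = H^2(S_b, \CC) \otimes H^1(E, \CC)$ of the functional $\int_{\Gamma_b}$ on $F^2H^3$. Contracting the lift with $\omega$ and projecting to $V_{\CC}$ gives a $V_{\CC}$-valued function $v$. If $\sigma$ generates $\mathscr{H}^{2, 0}$, then
\begin{equation} \label{horiz}
(dv, \sigma) = 0, \qquad \big\langle \delta Z(t), u \otimes \omega \big\rangle = (\partial_t v, u) \, \textrm{ for primitive } u \in \mathscr{H}^{1, 1}.
\end{equation}
The first identity is the horizontality of the normal function. In the second, $\delta Z$ is represented by the derivative of the lift.

Suppose that the period map of $B$ is \'etale. Then
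\begin{equation*}
f(\sigma) := (v, \sigma) = \int_{\Gamma_b} \sigma \wedge \omega
\end{equation*}
is a holomorphic function, homogeneous of degree $1$, on the cone over a connected open subset of $\mathscr{D}$. We call it a {\it potential} of $Z$. We say that it is {\it linear} if it is the restriction of a linear form on $V_{\CC}$.

\subsection{\it Proposition} \label{exist} --- {\it There exist a family $\mathscr{S}' \to U$ with \'etale period map and a fiberwise homologically trivial cycle $Z \in \CH^2(\mathscr{S}' \times E)$ having a non-linear potential.}

\begin{proof}
Start from any family $\mathscr{S}_0 \to U_0$ with \'etale period map. By Chen and Gounelas \cite{CG22}, a $K3$ surface over an algebraically closed field of characteristic $0$ contains a one-parameter family of curves of geometric genus $1$ with non-constant $j$-invariant. Apply this to the geometric generic fiber and spread out. We obtain a variety $U_1$ over $U_0$, an elliptic scheme $\mathscr{E} \to U_1$, and a dominant $U_0$-morphism $\phi \colon \mathscr{E} \to \mathscr{S}_0$. After shrinking $U_1$, the function $j$ avoids $0$ and $1728$, and it makes $U_1$ \'etale over $U_0 \times \mathbb{A}^1$.

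For a fiber $\phi \colon E' \to S$, consider the homologically trivial cycle
\begin{equation} \label{defZ}
(\phi, {\rm id})_*[E'] - \phi_*[E'] \times [0] - [\phi(0)] \times [E'] \in \CH^2(S \times E').
\end{equation}
These cycles form a family over $U_1$. Locally write $E' = \CC/(\mathbb{Z} + \mathbb{Z}\tau)$, with coordinate $z$. The period of $S$ and $\tau$ are coordinates on a polydisc in $U_1$. As in Section~\ref{potential}, we have a holomorphic function $F(\sigma, \tau) = \int_{\Gamma}\sigma \wedge dz$. As relative forms over $U_0$ we also have
\begin{equation*}
\phi^*\sigma = \lambda(\sigma, \tau)\, d\tau \wedge dz.
\end{equation*}
Since $\phi$ is dominant, we may assume that $\lambda$ does not vanish on the polydisc.

We claim that $\partial_{\tau}^2F = \pm\lambda$. Fix $S$ and $\sigma$, and identify $E'$ with $\R^2/\mathbb{Z}^2$ by $z = r_1 + \tau r_2$. Then $F = I_1 + \tau I_2$ with $I_k := \int_{\Gamma}\sigma \wedge dr_k$. The forms $\sigma \wedge dr_k$ are closed and independent of $\tau$, so $I_k$ varies by the integral over the chain swept out by (\ref{defZ}). The second term of (\ref{defZ}) contributes nothing, because $dr_k$ vanishes on it. Neither does the third, because $\sigma$ vanishes on the holomorphic curve $\tau \mapsto \phi(0)$. Thus, up to a common sign, $dI_k$ is the fiber integral of $\lambda\, d\tau \wedge (dr_1 + \tau dr_2) \wedge dr_k$. This gives $dI_2 = \pm\lambda\, d\tau$ and $dI_1 = -\tau\, dI_2$. Hence $\partial_{\tau}F = I_2$, and the claim follows.

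For a value $\tau_0$, the fiber of $j$ over $j(\tau_0)$ is \'etale over $U_0$. Take its component through the slice $\tau = \tau_0$, and let $U(\tau_0)$ be a connected finite \'etale cover of it on which $\mathscr{E}$ becomes constant.

Suppose that $F(\cdot, \tau)$ is linear for all $\tau$. By the claim, $\lambda(\cdot, \tau_0)$ is linear. Now $\sigma \mapsto \phi^*\sigma/(dj \wedge dz)$ is a linear form on the line bundle $\mathscr{H}^{2, 0}$ over all of $U(\tau_0)$, and on our slice it is a constant multiple of $\lambda$. So it is locally equal to $(a, \sigma)$ for a flat vector $a \neq 0$ of $V_{\CC}$. The periods span $V_{\CC}$, so analytic continuation shows that $a$ is monodromy invariant. By the theorem of the fixed part, its component $a^{0, 2}$ is flat. This component is non-zero, so the period map is constant, which is absurd.

The linear functions form a finite-dimensional space. Therefore $F(\cdot, \tau)$ is non-linear for all $\tau$ in some non-empty open set. This set contains a value $\tau_0$ for which $E'$ is isogenous to $E$. We take $U := U(\tau_0)$ and push the cycle (\ref{defZ}) forward along an isogeny $E' \to E$.
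\end{proof}

\subsection{\texorpdfstring{\!\!}{}} \label{coord} We fix such a cycle $Z$, together with its functions $v$ and $f$ over an open set $\mathscr{D}_0 \subset \mathscr{D}$. Let now $\mathscr{S} \to B$ be an arbitrary family, and let $\wp$ be a local period map near a point $b_0 \in B$. Choose isotropic vectors $e, e' \in V_{\CC}$ with $\wp(b_0) = [e]$ and $(e, e') = 1$, and put $N := \langle e, e' \rangle^{\perp}$. Then
\begin{equation*}
\sigma(x) := e + x - \frac{1}{2}(x, x)e', \qquad x \in N,
\end{equation*}
gives coordinates on $\mathscr{D}$ centered at $\wp(b_0)$. For $a, a' \in N$ we have
\begin{equation} \label{tube}
(\partial_a\sigma, \partial_{a'}\sigma) = (a, a'), \qquad \partial_a\partial_{a'}\sigma = -(a, a')e'.
\end{equation}
The linear functions are the combinations of $1$, the $(a, x)$ and $(x, x)$. Let $O$ be the non-empty open set of those $g \in {\rm O}(V_{\R})$ with $g\wp(b_0) \in \mathscr{D}_0$. For $g \in O$, put $f_g(x) := f\big(g\sigma(x)\big)$.

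\subsection{\it Proposition} \label{hecke} --- {\it For every rational $g \in O$, there is a fiberwise homologically trivial cycle $Z_g$ of codimension $2$ on $\mathscr{S} \times E$, defined over an \'etale neighborhood of $b_0$, with the following property. If $t, t'$ are tangent vectors at a point near $b_0$, and if $a := d\wp(t)$ and $a' := d\wp(t')$ satisfy $(a, a') = 0$, then}
\begin{equation*}
\big\langle \delta Z_g(t), t'\sigma \otimes \omega \big\rangle = \partial_a\partial_{a'}f_g.
\end{equation*}

\begin{proof}
After finite \'etale covers, the monodromy groups of $B$ and $U$ lie in one neat arithmetic subgroup $G \subset {\rm O}(V)$. Put $M := G\backslash\mathscr{D}$ and $M_g := (G \cap g^{-1}Gg)\backslash\mathscr{D}$. The identity and $g$ induce two finite \'etale maps $M_g \to M$. These maps and the period maps of $B$ and $U$ are algebraic \cite{Bor72}. Since $U \to M$ is \'etale, $B \times_M M_g \times_M U$ is \'etale over $B$. Let $B_g$ be its component through the point given by $b_0$, $\wp(b_0)$ and $g\wp(b_0)$.

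Over $B_g$, the map $g^{-1}$, extended so as to match the polarizations, is a flat Hodge isometry $H^2(S'_u, \Q) \to H^2(S_b, \Q)$. By Buskin \cite{Bus19}, every rational Hodge isometry between $K3$ surfaces is algebraic. A flat class that is algebraic on every fiber comes from a relative cycle. Indeed, the relative Chow variety has countably many components, so a cycle exists over a generically finite cover, and we take its normalized push-forward and its closure. Let $Z_g$ be the image of the pull-back of $Z$ under this relative correspondence.

Near $b_0$, the $V_{\CC}$-valued function of $Z_g$ is $v_g \circ \wp$, where $v_g(x) := g^{-1}v\big([g\sigma(x)]\big)$. We have $(v_g, \sigma) = f_g$ and $(dv_g, \sigma) = 0$, so $\partial_{a'}f_g = (v_g, \partial_{a'}\sigma)$. By (\ref{tube}),
\begin{equation*}
\partial_a\partial_{a'}f_g = (\partial_av_g, \partial_{a'}\sigma) - (a, a')(v_g, e').
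\end{equation*}
The last term is zero. As $\partial_{a'}\sigma$ and $t'\sigma$ differ by a multiple of $\sigma$, we conclude by (\ref{horiz}).
\end{proof}

\subsection{\it Lemma} \label{jets} --- {\it Let $W \subset \CC[[x]]$ be the closure, for coefficientwise convergence, of the span of the linear functions and of the $f_g$ with $g \in O$ rational. Then $W$ contains $(a, x)^k$ for every isotropic $a \in N$ and every $k \geq 2$.}

\begin{proof}
By density, $W$ contains $f_g$ for all $g \in O$. Differentiating along $g\exp(\varepsilon\xi)$, we see that $W$ is stable under every $\xi \in \mathfrak{so}(V_{\R})$, hence under $\mathfrak{so}(V_{\CC})$. Write $\vartheta$ for the Euler operator. On functions of degree $1$, the Lie algebra acts through $\mathfrak{so}(N)$, the operator $\vartheta - 1$, the derivatives $\partial_a$, and the operators
\begin{equation*}
K_a := (a, x)(\vartheta - 1) - \frac{1}{2}(x, x)\partial_a.
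\end{equation*}

Being closed and stable under $\vartheta$, the space $W$ contains the homogeneous components of its elements. Since $f$ is not linear, $W$ contains a homogeneous polynomial $R \notin \CC \cdot (x, x)$ of degree at least $2$. If $\deg R \geq 3$, some $\partial_aR$ has the same property. This is clear when $\deg R \geq 4$. When $\deg R = 3$, an identity $\partial_aR = \ell(a)(x, x)$ for all $a$ would give $\ell(a)(a', x) = \ell(a')(a, x)$, so $\ell = 0$ and $R = 0$. We may therefore take $\deg R = 2$.

The harmonic quadrics form an irreducible $\mathfrak{so}(N)$-module, so they all lie in $W$. They include $(a, x)^2$ for $a$ isotropic. Finally, $K_a(a, x)^k = (k - 1)(a, x)^{k + 1}$ for such $a$.
\end{proof}

\medskip
\section{\bf The product argument}
\medskip

\subsection{\texorpdfstring{\!\!}{}} \label{cases} Let $S$ be a $K3$ surface, and let $T \subset H^2(S, \Q)$ be its transcendental part. Suppose that an imaginary quadratic field $K$ acts on the Hodge structure $T$. Then $T_{\CC} = T_+ \oplus T_-$ is a sum of two eigenspaces, labeled so that $H^{2, 0}(S) \subset T_+$. The adjoint of $\alpha \in K$ is $\overline{\alpha}$ \cite{Zar83}, so $T_+$ and $T_-$ are isotropic and dual to each other.

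We treat two situations at once, each with its own subspace $P \subset H^2(S, \CC)$:

\smallskip
(a) $\mu(S) \geq 4$, and $P := T_{\CC}$;

(b) $\mu(S) \geq 2$, an imaginary quadratic field acts on $T$, and $P := T_+$.

\subsection{\it Theorem} \label{mainthm} --- {\it Let $S$ and $P$ be as in {\rm (a)} or {\rm (b)}, and let $E$ be an elliptic curve defined over $\Qbar$. Let $Y$ be a smooth projective variety, and let $c$ be a correspondence from $S^2 \times E^2$ to $Y$ that sends $\CH^4$ to $\CH^p$. Assume that the image of
\begin{equation*}
c^* \colon H^{2\dim Y - 2p + 2}(Y, \CC) \to H^6(S^2 \times E^2, \CC)
\end{equation*}
contains $P \otimes P \otimes \omega \otimes \omega$. Then $\Griff^p(Y)$ is infinite-dimensional.}

\medskip
The proof occupies Sections~\ref{spread} to~\ref{endproof}.

\subsection{\texorpdfstring{\!\!}{}} \label{spread} Spread out $S$, a primitive polarization, the algebraic projector onto $T$, and also $Y$ and $c$. We obtain families $\mathscr{S}$ and $\mathscr{Y}$ over a variety $B$ defined over $\Qbar$, such that the given data form the fiber at a $\Qbar$-generic point. In case (b) we also spread out the action of $K$. It is algebraic by \cite{Bus19}, since $K$ is spanned by the isometries $\alpha/\overline{\alpha}$.

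Then $P$ extends to a local subsystem that contains $\mathscr{H}^{2, 0}$, and the assumption on $c^*$ holds on every fiber. All $\Qbar$-generic fibers are conjugate under ${\rm Aut}(\CC/\Qbar)$, and conjugate varieties have isomorphic Griffiths groups. So it is enough to prove the theorem for a very general fiber $Y_b$.

The period map of $\mathscr{S}$ has generic rank $\mu(S)$. At a general point, the image of its differential contains an isotropic plane. In case (a) this holds for every complex quadratic space of dimension at least $4$. In case (b) the whole image is isotropic, because the derivatives of $\sigma$ lie in $T_+$. The pairs of tangent vectors whose images span an isotropic plane form an analytic space over $B$ whose image contains an open set. By Sard's theorem it has a local section. We thus obtain a point $b_0$ and holomorphic vector fields $t_1, t_2$ near $b_0$ such that, in the coordinates of Section~\ref{coord}, the vectors $a_i := d\wp(t_i)$ are independent and $(a_i, a_j) = 0$ for all $i, j$.

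Put $u_i := t_i\sigma \in \mathscr{H}^{1, 1}$. This vector differs from $\partial_{a_i}\sigma$ by a multiple of $\sigma$, so it lies in $P$. We have $t_ju_i = 0$, because $(t_ju_i, \sigma) = -(u_i, u_j) = 0$. Define
\begin{align*}
y_i & := (\sigma \otimes u_i - u_i \otimes \sigma) \otimes \omega \otimes \omega \in H^{5, 1}(S_b^2 \times E^2), \\
y & := (u_1 \otimes u_2 - u_2 \otimes u_1) \otimes \omega \otimes \omega \in H^{4, 2}(S_b^2 \times E^2).
\end{align*}
As $E$ is constant, $t_i\omega = 0$. Therefore
\begin{equation} \label{key}
t_1y_1 = t_2y_2 = 0, \qquad t_1y_2 = -t_2y_1 = y.
\end{equation}

Polarizable variations of Hodge structure are semisimple, so $c^*$ has a section $\iota$ over its image. This image contains $y_1, y_2$ and $y$. For a section $\eta$ of $\Omega_B^2 \otimes \mathscr{H}^{p - 2, p}(\mathscr{Y}/B)$ near $b_0$, we define the holomorphic function
\begin{equation*}
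\Phi(\eta) := \big\langle \eta(t_1, t_2), \iota y \big\rangle.
\end{equation*}

\subsection{\it Lemma} \label{kills} --- {\it If $\eta$ is decomposable, then $\Phi(\eta) = 0$.}

\begin{proof}
Take $\eta = \alpha \wedge \gamma$ with $\overline{\nabla}\gamma = 0$. Then $t_1\gamma(t_2) = t_2\gamma(t_1)$. Since the $t_i$ act skewly and commute with $\iota$, this gives
\begin{equation*}
\big\langle \gamma(t_1), \iota(t_2y_i) \big\rangle = \big\langle \gamma(t_2), \iota(t_1y_i) \big\rangle, \qquad i = 1, 2.
\end{equation*}
By (\ref{key}), the case $i = 1$ says that $\langle \gamma(t_1), \iota y \rangle = 0$, and the case $i = 2$ says that $\langle \gamma(t_2), \iota y \rangle = 0$. As $\eta(t_1, t_2) = \alpha(t_1)\gamma(t_2) - \alpha(t_2)\gamma(t_1)$, we are done.
\end{proof}

\subsection{\it End of proof} \label{endproof} --- For rational $g, g' \in O$, consider the cycle
\begin{equation*}
Z_{g, g'} := c_*(Z_g \times Z_{g'})
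\end{equation*}
on $\mathscr{Y}$, over an \'etale neighborhood of $b_0$. It is fiberwise homologically trivial, of codimension $p$ and level $2$. By Lemma~\ref{kills}, the germ $\Phi(\delta Z_{g, g'})$ does not depend on the representative of $\delta Z_{g, g'}$. Using $c^*\iota y = y$, formula (\ref{mult}) and Proposition~\ref{hecke}, we find $\Phi(\delta Z_{g, g'}) = \pm\Psi(f_g, f_{g'})$. Here
\begin{equation*}
\Psi(\varphi, \psi) := \varphi_{11}\psi_{22} - 2\varphi_{12}\psi_{12} + \varphi_{22}\psi_{11},
\end{equation*}
where $\varphi_{ij}(b)$ is the Hessian of $\varphi$ at $\wp(b)$, evaluated on $a_i(b)$ and $a_j(b)$.

We claim that these germs span an infinite-dimensional space over $\CC$. The map $\Psi$ is bilinear and continuous from $\CC[[x]] \times \CC[[x]]$ to the completed local ring of $B$ at $b_0$. If the span were finite-dimensional, it would be closed, and so would contain $\Psi(W, W)$. The isotropic vectors span $N$, so we can choose isotropic $a, a' \in N$ such that
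\begin{equation*}
\Delta := (a, a_1)(a', a_2) - (a, a_2)(a', a_1)
\end{equation*}
is non-zero at $b_0$. In particular $(a, \wp)$ vanishes to order exactly $1$ at $b_0$. By Lemma~\ref{jets}, for every $k \geq 0$ the set $\Psi(W, W)$ contains
\begin{equation*}
\Psi\big((a, x)^{k + 2}, (a', x)^2\big) = 2(k + 2)(k + 1)\,(a, \wp)^k\Delta^2.
\end{equation*}
This germ vanishes to order exactly $k$. The claim follows.

Given $r$, choose $r$ of the cycles $Z_{g, g'}$ with linearly independent germs. They are defined over a common connected \'etale neighborhood $B'$ of $b_0$. Let $Z'$ be a non-trivial rational combination of them. Then $\Phi(\delta Z')$ is a non-zero germ. By Lemma~\ref{kills}, the invariant $\delta Z'$ is not decomposable on any dense Zariski-open subset of $B'$. By Theorem~\ref{voisin}, the cycle $Z'$ is not algebraically trivial on a very general fiber. There are only countably many $Z'$, so $\dim\Griff^p(Y_b) \geq r$ for very general $b \in B$. As $r$ is arbitrary, Theorem~\ref{mainthm} is proved. \qed

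\subsection{\it Corollary} \label{triple} --- {\it If $\mu(S) \geq 4$ and $S_0$ is a $K3$ surface of Picard number $20$, then $\Griff^4(S \times S \times S_0)$ is infinite-dimensional.}

\begin{proof}
By Shioda and Inose \cite{SI77}, the surface $S_0$ has a dominant rational map to the Kummer surface of a product of two isogenous elliptic curves with complex multiplication. If $E$ is one of them, we get a correspondence $c_0$ from $E^2$ to $S_0$ with $c_0^*H^{2, 0}(S_0) = \CC \cdot \omega \otimes \omega$. Apply Theorem~\ref{mainthm} to $c := {\rm id}_{S^2} \times c_0$.
\end{proof}

\subsection{\texorpdfstring{\!\!}{}} We turn to case (b). Put $m := \dim_KT$. The periods lie in $\mathbb{P}(T_+)$, so $m \geq 3$. Let $E$ have complex multiplication by $K$. The lines $\wedge^mT_+$ and $\wedge^mT_-$ span a rational Hodge substructure of $T^{\otimes m} \subset H^{2m}(S^m, \Q)$. It has type $(m + 1, m - 1) + (m - 1, m + 1)$ and carries an action of $K$. It is therefore a Tate twist of the transcendental part of $H^2(E^2, \Q)$. We need this identification to be algebraic:

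\smallskip
(D) there is an algebraic correspondence $\kappa \colon H^2(E^2, \Q) \to H^{2m}(S^m, \Q)$ such that $\kappa(\omega \otimes \omega)$ spans $\wedge^mT_+$.

\subsection{\it Proposition} \label{hilb} --- {\it Assume {\rm (b)} and {\rm (D)}, and put $n_0 := 3 + m(m + 1)/2$. A correspondence $c$ as in Theorem~\ref{mainthm} exists in each of the following cases:}

\smallskip
(i) {\it $Y = S^{m + 2}$ and $p = m + 3$;}

(ii) {\it $Y = S^{[n]}$, with $n \geq n_0$ and $n_0 + 1 \leq p \leq 2n - n_0 + 1$.}

\smallskip
\noindent {\it In particular, $\Griff^p(Y)$ is infinite-dimensional in these cases.}

\begin{proof}
We may assume that $\kappa$ factors through the projector onto the transcendental part of $H^2(E^2, \Q)$. Recall that $T_+$ is isotropic and dual to $T_-$. So for a suitable volume form $\det$ on $T_+$, and for all $\alpha_i \in T_+$,
\begin{equation} \label{det}
\kappa^*(\alpha_1 \otimes \cdots \otimes \alpha_m) = \det(\alpha_1, \ldots, \alpha_m)\, \omega \otimes \omega.
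\end{equation}
This proves (i), with $c := {\rm id}_{S^2} \times \kappa$.

For (ii) we use Nakajima's theorem \cite{Nak97}. The space $\bigoplus_nH^*(S^{[n]}, \Q)$ is the symmetric algebra on the copies $\mathfrak{q}_i\big(H^*(S, \Q)\big)$, $i \geq 1$, of $H^*(S, \Q)$. Multiplication by $\mathfrak{q}_i(\alpha)$ raises $n$ by $i$ and the degree by $2i - 2 + \deg\alpha$, and the map $\alpha \otimes \beta \mapsto \mathfrak{q}_i(\alpha)\beta$ is an algebraic correspondence.

Write $n - n_0 = i + j + k$ and $p - n_0 - 1 = j + 2k$ with $i, j, k \geq 0$, and let $h$ be an ample class on $S$. Consider the correspondence from $S^2 \times S^m$ to $S^{[n]}$ that sends $\beta_1 \otimes \beta_2 \otimes \alpha_1 \otimes \cdots \otimes \alpha_m$ to
\begin{equation*}
\mathfrak{q}_1(1)^i\,\mathfrak{q}_1(h)^j\,\mathfrak{q}_1(h^2)^k \cdot \mathfrak{q}_1(\beta_1)\,\mathfrak{q}_2(\beta_2) \cdot \mathfrak{q}_1(\alpha_1)\,\mathfrak{q}_2(\alpha_2) \cdots \mathfrak{q}_m(\alpha_m).
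\end{equation*}
It maps $T^{\otimes (m + 2)}$ to $H^{2p - 2}(S^{[n]}, \Q)$. It is injective on the subspace $A \subset T^{\otimes (m + 2)}$ of tensors that are symmetric in $(\beta_1, \alpha_1)$ and in $(\beta_2, \alpha_2)$. Precompose it with the orthogonal projector onto $A$, which is algebraic, and call the result $\nu$. Then $\nu^*$ has image $A$.

Put $c := \nu \circ ({\rm id}_{S^2} \times \kappa)$. For any basis $\alpha_1, \ldots, \alpha_m$ of $T_+$, the tensor $\alpha_1 \otimes \alpha_2 \otimes \alpha_1 \otimes \cdots \otimes \alpha_m$ lies in $A_{\CC}$. By (\ref{det}), the image of $c^*$ contains $\alpha_1 \otimes \alpha_2 \otimes \omega \otimes \omega$. As the basis varies, these elements span $T_+ \otimes T_+ \otimes \omega \otimes \omega$.
\end{proof}

\subsection{\it Proposition} \label{example} --- {\it Let $q$ be a very general monic quartic polynomial, and let $S$ be the minimal elliptic surface $y^2 = x^3 + q(s)^2$. Then $S$ is a $K3$ surface satisfying {\rm (b)} and {\rm (D)}, with $K = \Q(\sqrt{-3})$ and $m = 3$.}

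\begin{proof}
The surface has four fibers of type IV and one of type ${\rm IV}^*$. Its Euler number is $24$, so it is a $K3$ surface. Consider the curves
\begin{equation*}
C \colon z^3 = q(s), \qquad E \colon y^2 = x^3 + 1,
\end{equation*}
with $\omega = dx/y$, and let $\zeta$ be a primitive cube root of unity. The map $(s, z, x, y) \mapsto (s, xz^2, yz^3)$ identifies $S$ birationally with the quotient of $C \times E$ by $(z, x) \mapsto (\zeta z, \zeta x)$.

The holomorphic forms on $C$ are spanned by $ds/z$, $ds/z^2$ and $s\,ds/z^2$. So the eigenspace $H \subset H^1(C, \CC)$ containing $ds/z$ has dimension $3$, and its $(1, 0)$-part is a line. The invariant part $T'$ of $H^1(C, \Q) \otimes H^1(E, \Q)$ has complexification $(H \otimes \omega) \oplus (\overline{H} \otimes \overline{\omega})$. It carries an action of $K$, embeds in $H^2(S, \Q)$ by an algebraic correspondence, and contains $T$.

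The line $\CC \cdot ds/z \subset H$ determines the polarized Hodge structure of $C$, and the curves $C$ depend on two moduli. By the Torelli theorem, this line fills an open subset of $\mathbb{P}(H)$ as $q$ varies. Hence, for very general $q$, we have $\mu(S) = 2$ and $T'$ contains no Hodge class. So $T = T'$ and $T_+ = H \otimes \omega$. This proves (b).

For (D), let $G$ be the group acting on $C^3$ that is generated by $\mathfrak{S}_3$ and by the triples of cube roots of unity with product $1$. Write $q = \prod_{k = 1}^4(s - e_k)$. To a point $(s_i, z_i)_{1 \leq i \leq 3}$ of $C^3$, attach the cubic $R := \prod_i(s - s_i)$ and the numbers $w := z_1z_2z_3$ and $w_k := R(e_k)$. By Lagrange interpolation, $C^3/G$ is birational to the threefold
\begin{equation*}
w^3 = w_1w_2w_3w_4, \qquad \sum_k w_k/q'(e_k) = 1.
\end{equation*}
Extracting cube roots of the $w_k$, we see that it is dominated by a smooth cubic threefold, and so is unirational. By Bloch and Srinivas \cite{BS83}, the third cohomology of a resolution of $C^3/G$ is supported on a divisor. Hence $H^3(C^3, \Q)^G$ is the image, under an algebraic correspondence, of the first cohomology of a disjoint union of smooth projective surfaces.

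Now $\wedge^3H \oplus \wedge^3\overline{H}$ defines a Hodge substructure of $H^3(C^3, \Q)^G$. It has rank $2$ and an automorphism of order $3$, and $\wedge^3H$ has type $(1, 2)$. So it is isomorphic to $H^1(E, \Q)(-1)$. By semisimplicity, the isomorphism lifts to the first cohomology of the surfaces above, and the lift is algebraic by the Lefschetz theorem on $(1, 1)$-classes. We obtain an algebraic correspondence $H^1(E, \Q) \to H^3(C^3, \Q)$ that sends $\overline{\omega}$ to a generator of $\wedge^3H$.

There is also a morphism of Hodge structures $H^2(E^2, \Q)(-1) \to H^4(E^4, \Q)$ that sends $\omega \otimes \omega$ to a non-zero multiple of $\overline{\omega} \otimes \omega^{\otimes 3}$. It is algebraic, since Hodge classes on powers of an elliptic curve are polynomials in divisor classes. Let $\kappa$ be the composition
\begin{equation*}
H^2(E^2, \Q) \to H^4(E \times E^3, \Q) \to H^6(C^3 \times E^3, \Q) \to H^6(S^3, \Q).
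\end{equation*}
It sends $\omega \otimes \omega$ to a generator of $\wedge^3(H \otimes \omega) = \wedge^3T_+$.
\end{proof}

\subsection{\it Corollary} \label{dense} --- {\it The theorem of the introduction holds.}

\begin{proof}
Let $S$ be as in Proposition~\ref{example}. Then $n_0 = 9$, and $T$ has signature $(2, 4)$. Fix a component of the moduli space, and let $V'$ be the primitive rational second cohomology of its members, with the Beauville-Bogomolov form. It has signature $(2, 20)$, so $T$ embeds isometrically in $V'$ by the Hasse-Minkowski theorem. The image of $H^{2, 0}(S)$ is a point of the period domain of $V'$, and its ${\rm O}(V')$-orbit is dense. By the local Torelli theorem, the varieties $X$ whose period lies in this orbit are dense in the component.

For such an $X$, Witt's theorem extends the embedding of $T$ to an isometry $H^2(S^{[n]}, \Q) \to H^2(X, \Q)$. It preserves the periods, so it is a Hodge isometry. By Markman \cite{Mar24}, a rational Hodge isometry between projective varieties of $K3^{[n]}$-type lifts to an algebraic correspondence that induces an isomorphism on total cohomology and preserves the grading up to sign. That is, it sends $H^k$ to $H^k$ for all $k$, or to $H^{4n - k}$ for all $k$.

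The range $10 \leq p \leq 2n - 8$ corresponds to $18 \leq 2p - 2 \leq 4n - 18$, which is stable under $k \mapsto 4n - k$. So, for each $p$ in this range, we may compose a correspondence from Proposition~\ref{hilb}~(ii) with a homogeneous component of Markman's correspondence, to obtain one that sends $\CH^4(S^2 \times E^2)$ to $\CH^p(X)$. The image of $c^*$ is unchanged, and Theorem~\ref{mainthm} applies with $Y = X$.
\end{proof}

\subsection{\it Remarks} --- (i) Condition (D) is an instance of the Hodge conjecture for the product of $S^m$ with the Kummer surface of $E^2$. A proof of the Hodge conjecture for all products of $K3$ surfaces is announced in \cite{OAI26}. Granting it, Proposition~\ref{hilb} applies to every $K3$ surface as in (b). We have not used that result.

\smallskip
\noindent (ii) The cases $n \leq 8$, and the case of a very general variety of $K3^{[n]}$-type, are not decided here. Our argument needs the constant Hodge structure $\wedge^m_KT$, which a very general variety does not provide.

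\end{document}
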